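\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}

\newcommand{\NTP}{\operatorname{NTP}}
\newcommand{\NIP}{\operatorname{NIP}}
\newcommand{\inp}{\operatorname{inp}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Tord}{T_{\mathrm{ord}}}
\newcommand{\Tcirc}{T_{\mathrm{circ}}}
\newcommand{\eps}{\varepsilon}

\title{$\NTP_2$ theories and the strict order property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
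We construct an $\NTP_2$ theory which is not simple and does not have the strict order property, answering a question of Chernikov. The same construction gives a simple theory in which Lascar strong types differ from strong types, so simple theories need not eliminate hyperimaginaries.
\end{abstract}

\section{Introduction}

One of the starting points of Shelah's classification theory \cite{Sh90} is that instability has only two sources: an unstable theory has the independence property or the strict order property. Thus an $\NIP$ theory is unstable exactly when it defines a partial order with an infinite chain. The class of $\NTP_2$ theories is related to simple theories in much the same way as $\NIP$ is related to stability. Our subject is whether Shelah's dichotomy extends to this class. We first fix the terminology.

\begin{defn}
Let $T$ be a complete theory with monster model $\M$.
\begin{enumerate}
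\item An \emph{$\inp$-pattern} of depth $\kappa$ is an array of formulas $(\phi_i(x,a_{i,j}):i<\kappa,\ j<\omega)$ such that the $i$th row is $k_i$-inconsistent for some finite $k_i$, while any choice of one formula from each row is consistent.
\item $T$ is $\NTP_2$ if for some $\kappa$ it has no $\inp$-pattern of depth $\kappa$, and \emph{strong} if one can take $\kappa=\omega$. It is \emph{$\inp$-minimal} if one can take $\kappa=2$ for patterns in a single variable $x$.
\item $T$ has the \emph{strict order property} if some formula with parameters defines a strict partial order on tuples from $\M$ which has an infinite chain.
\end{enumerate}
\end{defn}

Valued fields supply the basic examples of $\NTP_2$ structures that are neither simple nor $\NIP$.

\begin{fact}[Chernikov and Simon \cite{CS19}]
Ultraproducts of the fields $\mathbb{Q}_p$ are $\inp$-minimal, and in particular $\NTP_2$.
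\end{fact}

In a non-principal ultraproduct the pseudofinite residue field is responsible for the independence property, and the ordering of the value group is responsible for the failure of simplicity. A definable order is also present in the other standard non-simple examples, such as bounded pseudo real closed and pseudo $p$-adically closed fields \cite{Mo17} and valued difference fields \cite{CH14}. Chernikov \cite{Ch14} asked whether this is forced: \emph{is every $\NTP_2$ theory without the strict order property simple?} See \cite{Mu26} for a recent discussion of the question in connection with the dependent dividing conjecture. We show that the answer is negative.

\begin{thm}\label{thm:main}
There is a complete theory, in a language consisting of one binary relation, which is $\NTP_2$, is not simple, and does not have the strict order property. Moreover, in this theory every definable binary relation on tuples which has an infinite chain has a directed cycle.
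\end{thm}

Here an infinite chain for $\phi(u,v)$ is a sequence $(a_i)_{i<\omega}$ with $\phi(a_i,a_j)$ for all $i<j$. The last assertion rules out the strong order property of \cite{Sh96} as well.

Our method also applies to a problem about simple theories which goes back to the work of Kim and Pillay \cite{KP97}. We refer to \cite{Ca11} for background.

\begin{defn}
\begin{enumerate}
\item Two tuples have the same \emph{strong type} if no $\emptyset$-definable equivalence relation with finitely many classes separates them. They have the same \emph{Lascar strong type} if no automorphism-invariant equivalence relation with boundedly many classes separates them.
\item $T$ \emph{eliminates hyperimaginaries} if, on the realizations of any complete type over $\emptyset$, every equivalence relation type-definable over $\emptyset$ agrees with an intersection of $\emptyset$-definable equivalence relations.
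\end{enumerate}
\end{defn}

Lascar strong types and strong types coincide in simple theories that are small \cite{Ki98} or low \cite{Bu99}, and supersimple theories eliminate hyperimaginaries \cite{BPW01}. It has long been asked whether these conclusions hold in all simple theories. The related stable forking conjecture was recently refuted by Freitag and Mutchnik \cite{FM26}. We know of no earlier example of the following kind.

\begin{thm}\label{thm:lascar}
There is a simple theory in a countable language in which two elements have the same strong type and different Lascar strong types. This theory does not eliminate hyperimaginaries.
\end{thm}

The idea behind Theorem \ref{thm:main} is to replace a linear order by a \emph{random} linear order, as in Keisler's randomizations \cite{Ke99,BK09}. By a theorem of Ben Yaacov \cite{BY09}, random linear orders are $\NIP$ in the sense of continuous logic. On the other hand, for any $\eps>0$ the relation ``$u<v$ with probability greater than $1-\eps$'' has cycles, by Condorcet's paradox. We therefore look for a first-order structure in which each formula sees the probabilities only approximately.

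It is easy to record probabilities by finitely valued labels with some tolerance. The difficulty is that quantifiers over such labels tend to recover exact thresholds. To prevent this, we let each element slightly exceed the tolerance on a few other elements, which it names by unary functions. A convexity argument keeps these errors under control. Theorem \ref{thm:lascar} comes from the same construction applied to the circle, the traditional source of non-trivial Lascar strong types. Keeping a relation sparse by bounding out-degrees is an idea familiar from the work of Evans \cite{Ev05}, and the use of infinitely many levels with growing bounds resembles the non-low theory of Casanovas and Kim \cite{CK98}.

The proof has three parts. In Section \ref{sec:labels} we define a universal class of structures approximating a given system of compact spaces. In Section \ref{sec:qe} we show that this class has a model companion with quantifier elimination. In Section \ref{sec:reduction} we reduce questions about dividing to questions about the compact spaces and prove both theorems. We end with some questions.

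\section{Approximation of positions by labels}\label{sec:labels}

We write $Yx$ for $Y\cup\{x\}$, where it is understood that $x\notin Y$.

\medskip\noindent
\textbf{Assumptions}
\begin{itemize}
\item For each finite set $I$ we are given a non-empty compact metric space $(P(I),d)$, which is a single point if $|I|\leq1$.
\item Each injection $J\to I$ induces, functorially, a $1$-Lipschitz map $P(I)\to P(J)$. For $J\subseteq I$ the image of $\nu\in P(I)$ is written $\nu_J$. A \emph{position} on an arbitrary set $A$ is a compatible family $\mu=(\mu_I)$, where $I$ ranges over the finite subsets of $A$ and $\mu_I\in P(I)$.
\item The following hold for every finite $Y$ and every $\nu\in P(Yx)$.
\begin{itemize}
\item[(P1)] If $\mu$ is a position on $A\supseteq Y$, $x\notin A$ and $\mu_Y=\nu_Y$, then some position on $Ax$ extends both $\mu$ and $\nu$.
\item[(P2)] For any $\rho\in P(Y)$ there is $\nu'\in P(Yx)$ with $\nu'_Y=\rho$ and $d(\nu,\nu')\leq d(\nu_Y,\rho)$.
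\item[(P3)] Let $Z\subseteq Y$, let $\nu'\in P(Zx)$ satisfy $\nu'_Z=\nu_Z$, and let $\lambda\in[0,1]$. Then there is $\nu^\lambda\in P(Yx)$ with $\nu^\lambda_Y=\nu_Y$ and $d(\nu^\lambda,\nu)\leq\lambda$, such that
\[
d(\nu^\lambda_J,\xi)\leq(1-\lambda)\,d(\nu_J,\xi)+\lambda\,d(\nu'_J,\xi)
\]
whenever $J\subseteq Zx$, $\xi\in P(J)$, and both distances on the right are at most $1/8$.
\end{itemize}
\end{itemize}

\begin{example}[Random orders]\label{ex:ord}
Let $P(I)$ be the set of probability distributions on the linear orders of $I$, with the total variation distance. The restriction maps take marginals.

A distribution $\nu\in P(Yx)$ gives, for each order of $Y$, a conditional distribution of the gap of $Y$ occupied by $x$. For orders of probability zero we choose it arbitrarily. To get (P1), take a finite $I$ with $Y\subseteq I\subseteq A$, sample an order from $\mu_I$, and choose a gap of $Y$ by this conditional distribution. Put $x$ immediately above the lower endpoint of the gap, or below all of $I$ if there is no lower endpoint. The resulting distributions are compatible as $I$ varies. To get (P2), combine the same conditional distribution with $\rho$. For (P3), use (P1) to extend $\nu_Y$ and $\nu'$ to some $\nu''\in P(Yx)$, and put $\nu^\lambda=(1-\lambda)\nu+\lambda\nu''$.
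\end{example}

\begin{example}[The circle]\label{ex:circ}
Let $P(I)$ be the set of maps $I\to\mathbb{R}/\mathbb{Z}$ modulo addition of a constant, with
\[
d(\nu,\nu')=\max_{u,v\in I}\big\|(\nu(u)-\nu(v))-(\nu'(u)-\nu'(v))\big\|,
\]
where $\|\cdot\|$ is the distance to $0$. A position on $A$ is then a map $A\to\mathbb{R}/\mathbb{Z}$ up to a constant, and (P1) is clear. In (P2) we may assume that there is some $y_0\in Y$, and we extend $\rho$ so that $\nu'(x)-\nu'(y_0)=\nu(x)-\nu(y_0)$.

For (P3), choose representatives of $\nu$ and $\nu'$ that agree on $Z$. Obtain $\nu^\lambda$ from $\nu$ by moving $x$ a fraction $\lambda$ of the way along a shortest arc from $\nu(x)$ to $\nu'(x)$. Let $J$ and $\xi$ be as in (P3), with $x\in J$. For each $y\in J\setminus\{x\}$, the arc lies within $1/8$ of the point $\nu(y)+\xi(x)-\xi(y)$, so the distance to this point is convex along the arc. Pairs not involving $x$ do not move. Hence $d(\nu^\lambda_J,\xi)$ is a convex function of $\lambda$.
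\end{example}

We return to the general assumptions. For $s\geq1$ and $0\leq k\leq s$, define
\[
\eps_1=\frac1{100},\qquad \delta_s=\eps_{s+1}=\Big(\frac{\eps_s}{8}\Big)^{s+2},\qquad g_{s,k}=\Big(\frac{\eps_s}{8}\Big)^{k+1}.
\]
We will use the inequalities
\begin{equation}\label{eq:const}
\sum_{t>s}\eps_t\leq2\delta_s,\qquad 8\delta_s\leq g_{s,k}\leq\frac{\eps_s}{8},\qquad 3\delta_s<\frac1{12}.
\end{equation}
For $r\geq1$ and $|J|\leq r$, fix a finite set $N_r(J)\subseteq P(J)$ which comes within $\delta_r/2$ of every point. We choose these sets compatibly with bijections.

The language $L$ has the following symbols \emph{of level $r$}, for each $r\geq1$:
\begin{itemize}
\item unary function symbols $f_{r,1},\ldots,f_{r,r}$;
\item a $k$-ary relation symbol for each $1\leq k\leq r$ and each element of $N_r(\{1,\ldots,k\})$.
\end{itemize}
We only consider $L$-structures in which the relations encode an assignment of one \emph{label} $\ell_r(J)\in N_r(J)$ to each set $J$ of at most $r$ elements. That is, a relation holds of a tuple exactly when its entries are distinct and the set they enumerate has the corresponding label. This is a universal condition. We allow the empty structure, and $\ell_r(\emptyset)$ is the only point of $P(\emptyset)$.

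If $v=f_{r,i}(u)\neq u$, we say that there is an \emph{arrow} of level $r$ from $u$ to $v$. Let $F_r(u)$ be the set of targets of the arrows of level $r$ from $u$, so $|F_r(u)|\leq r$. A finite set $J$ is \emph{$r$-centred} if $J\subseteq\{u\}\cup F_r(u)$ for some $u\in J$.

The \emph{$s$-diagram} of a finite set $I$ lists the labels of level at most $s$ on subsets of $I$, and the equations $f_{r,i}(u)=v$ with $r\leq s$ that hold between distinct $u,v\in I$. For given $s$ and $I$ there are finitely many possible $s$-diagrams.

\begin{defn}\label{def:feasible}
Let $|Y|\leq s$, and let $D$ be the $(s-1)$-diagram of $Yx$ in some structure, with $x$ distinguished. For $\nu\in P(Yx)$, let $e_D(\nu)$ be the maximum of $0$ and all the numbers
\begin{equation}\label{eq:term}
d(\nu_J,\ell_r(J))-\delta_r-\sum_{\substack{r<t<s\\ J\text{ is }t\text{-centred}}}\eps_t
\qquad(r<s,\ \ x\in J\subseteq Yx,\ \ |J|\leq r).
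\end{equation}
For $\rho\in P(Y)$ put
\[
h_D(\rho)=\min\{e_D(\nu):\nu\in P(Yx),\ \nu_Y=\rho\}.
\]
The pair $(Y,x)$ is \emph{$s$-feasible} if $h_D(\ell_s(Y))\leq\eps_s-g_{s,|Y|}$.
\end{defn}

Thus $h_D(\rho)$ is the least extra tolerance needed to place $x$ over $\rho$ with the labels prescribed by $D$. The function $e_D$ is $1$-Lipschitz, hence so is $h_D$ by (P2). Note that $s$-feasibility depends only on the finite data $D$ and $\ell_s(Y)$, and that $(\emptyset,x)$ is always $s$-feasible.

\begin{defn}
A structure $A$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] The arrows, of all levels together, form no directed cycle.
\item[(A2)] There is a position $\mu$ on $A$ such that for all $r$ and all $J\subseteq A$ with $|J|\leq r$,
\[
d(\mu_J,\ell_r(J))\leq\delta_r+\sum_{\substack{t>r\\ J\text{ is }t\text{-centred}}}\eps_t.
\]
\item[(A3)] For all $s$, all $x\in A$ and all $Y\subseteq F_s(x)$, the pair $(Y,x)$ is $s$-feasible.
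\end{itemize}
\end{defn}

By \eqref{eq:const}, condition (A2) implies
\begin{equation}\label{eq:close}
d(\mu_J,\ell_r(J))\leq3\delta_r.
\end{equation}
So $\mu_J=\lim_r\ell_r(J)$ is determined by the quantifier-free type of $J$, and we call $\mu$ \emph{the position of $A$}. A label $\ell_r(J)$ is \emph{honest} if it is within $\delta_r$ of $\mu_J$.

\begin{rem}
The admissible structures are the models of a universal theory. Indeed, (A1) and (A3) are universal conditions, and (A2) passes to substructures. It also passes to ultraproducts: take ultralimits of the positions in the compact spaces $P(J)$, and note that the series in (A2) converges uniformly.
\end{rem}

\begin{lem}[Gluing]\label{lem:glue}
Let the set $A$ be a union of admissible structures $A_\alpha$, any two of which meet in a common substructure. Let $\mu$ be a position on $A$ extending the position of each $A_\alpha$. Give arbitrary labels, honest with respect to $\mu$, to the finite sets that are not contained in any $A_\alpha$. Then $A$ is admissible, with position $\mu$.
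\end{lem}
\begin{proof}
All functions are unary, so they are well defined on $A$. If $u\in A_\alpha$, then $A_\alpha$ contains every set $F_s(u)$ and every directed path starting at $u$. This gives (A1) and (A3). The inequality in (A2) is inherited if $J$ lies in some $A_\alpha$, and follows from honesty otherwise.
\end{proof}

\section{Quantifier elimination}\label{sec:qe}

The main point is that feasibility, which (A3) requires only when $x$ has arrows to all of $Y$, holds much more generally. This is the only place where (P3) is used.

\begin{lem}\label{lem:key}
Let $Yx$ be a subset of an admissible structure, with $|Y|\leq s$. If there is no arrow of level $s$ from $Y$ to $x$, then $(Y,x)$ is $s$-feasible.
\end{lem}
\begin{proof}
Let $\mu$ be the position of the structure, and write $\eps=\eps_s$, $\delta=\delta_s$, $g_k=g_{s,k}$. Put $Z=Y\cap F_s(x)$. If $Z=Y$ we are done by (A3), so assume $|Z|<|Y|$. Let $D$ and $D'$ be the $(s-1)$-diagrams of $Yx$ and $Zx$.

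By (A3) the pair $(Z,x)$ is $s$-feasible. Using \eqref{eq:close} and the Lipschitz property of $h_{D'}$, we find $\nu'\in P(Zx)$ such that
\[
\nu'_Z=\mu_Z,\qquad e_{D'}(\nu')\leq\eps-g_{|Z|}+3\delta\leq\eps.
\]
Apply (P3) to $\nu=\mu_{Yx}$, this $\nu'$, and $\lambda=\eps/4$. Note that $\lambda g_{|Z|}=2g_{|Z|+1}\geq2g_{|Y|}$. We estimate each of the terms \eqref{eq:term} at $\nu^\lambda$.

\smallskip\noindent
\textbf{Case 1}: $J\subseteq Zx$.

By (A2), the value of the term at $\nu$ is at most $\sum_{t\geq s}\eps_t\leq\eps+2\delta$. Its value at $\nu'$ is at most $\eps-g_{|Z|}+3\delta$. Both $\nu_J$ and $\nu'_J$ are within $\delta_r+\sum_{t>r}\eps_t<1/8$ of $\ell_r(J)$. So the inequality in (P3) applies, and the value at $\nu^\lambda$ is at most
\[
\eps+3\delta-\lambda g_{|Z|}\leq\eps+3\delta-2g_{|Y|}.
\]

\smallskip\noindent
\textbf{Case 2}: $J\not\subseteq Zx$.

Then $J$ is not $s$-centred. Indeed, $x$ is not a centre by the definition of $Z$, and no element of $Y$ is a centre because $x\in J$ receives no arrow of level $s$ from $Y$. By (A2), the value of the term at $\nu$ is at most $2\delta$. Since $d(\nu^\lambda,\nu)\leq\lambda$ and $2g_{|Y|}\leq\eps/4$, the value at $\nu^\lambda$ is at most
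\[
2\delta+\eps/4\leq\eps+3\delta-2g_{|Y|}.
\]

\smallskip
As $\nu^\lambda_Y=\mu_Y$, we obtain $h_D(\mu_Y)\leq\eps+3\delta-2g_{|Y|}$. Now \eqref{eq:close} and \eqref{eq:const} give
\[
h_D(\ell_s(Y))\leq\eps+6\delta-2g_{|Y|}\leq\eps-g_{|Y|}.\qedhere
\]
\end{proof}

It follows that a finite amount of information about $Y$ is enough to guarantee a one-point extension.

\begin{lem}\label{lem:ext}
Let $A$ and $B$ be admissible. Suppose that $Y\subseteq A$ and $Y'\subseteq B$ are enumerated sets of the same size, at most $s$, with the same $s$-diagram. Let $x'\in B\setminus Y'$ receive no arrow from $Y'$. Then $A$ has an admissible one-point extension $Ax$ such that:
\begin{itemize}
\item[$(*)$] $Yx$ and $Y'x'$ have the same $(s-1)$-diagram, and $f_{r,i}(x)\in Yx$ for all $i\leq r<s$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\mu$ be the position of $A$, and let $D$ be the $(s-1)$-diagram of $Y'x'$, transported to $Yx$. By Lemma \ref{lem:key} the pair $(Y',x')$ is $s$-feasible. Since $Y$ and $Y'$ have the same label of level $s$, \eqref{eq:close} gives
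\[
h_D(\mu_Y)\leq\eps_s-g_{s,|Y|}+3\delta_s\leq\eps_s.
\]
By (P1) we can therefore extend $\mu$ to $Ax$ so that $e_D(\mu_{Yx})\leq\eps_s$.

Give $x$ the arrows of level less than $s$ prescribed by $D$. Let $f_{s,1}(x),\ldots,f_{s,|Y|}(x)$ enumerate $Y$, and let all remaining functions fix $x$. For $x\in J\subseteq Yx$ and $r<s$, take the label $\ell_r(J)$ from $D$. Choose all the other new labels honestly. Then $(*)$ holds, and we check admissibility.
\begin{itemize}
\item (A1) holds because $x$ receives no arrow.
\item (A2) needs checking only for the labels taken from $D$. The sets carrying them are now $s$-centred, so the required inequality follows from $e_D(\mu_{Yx})\leq\eps_s$.
\item (A3) needs checking only for pairs $(Z,x)$ with $Z\subseteq F_t(x)$. Here $Z\subseteq Y$; let $Z'\subseteq Y'$ be the corresponding set. If $t<s$, then $Z'\subseteq F_t(x')$, so $(Z',x')$ is $t$-feasible by (A3) in $B$. If $t=s$, then $(Z',x')$ is $t$-feasible by Lemma \ref{lem:key}. In both cases the data defining $t$-feasibility are the same for $(Z,x)$ as for $(Z',x')$. If $t>s$, then $Z$ is empty.\qedhere
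\end{itemize}
\end{proof}

Consider the admissible structures $A$ with the following property: for all $s,Y,B,Y',x'$ as in Lemma \ref{lem:ext}, some $x\in A\setminus Y$ satisfies $(*)$. For each $s$ only finitely many pairs of diagrams are involved, so these structures are the models of a first-order theory $T$. By Lemma \ref{lem:ext} and a union of chains argument, every admissible structure extends to a model of $T$. In particular $T$ is consistent.

\begin{prop}\label{prop:qe}
$T$ is complete and has quantifier elimination. If $A\subseteq B$ are small admissible structures, then every embedding of $A$ into the monster model $\M$ of $T$ extends to $B$.
\end{prop}
\begin{proof}
Let $A\subseteq B$ be admissible, and let $M\supseteq A$ be a $(|B|+\aleph_0)^+$-saturated model of $T$. We show that $B$ embeds into $M$ over $A$. Quantifier elimination then follows by the usual embedding test, and completeness follows because $A$ may be empty.

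\begin{claim}
Let $Y\subseteq A$ and $X\subseteq B\setminus A$ be finite, and let $n<\omega$. There is an injection $\iota:Y\cup X\to M$ which is the identity on $Y$, preserves the $n$-diagram, and sends fixed points of $f_{r,i}$ to fixed points of $f_{r,i}$ for all $i\leq r\leq n$.
\end{claim}
\begin{proof}
We use induction on $|X|$, for all $n$ at once. The case $X=\emptyset$ is trivial. Otherwise, by (A1) some $x'\in X$ receives no arrow from $X$. It receives none from $Y$ either, since $A$ is a substructure. Put $Y'=Y\cup(X\setminus\{x'\})$ and take $s>\max(n,|Y'|)$. By induction there is a suitable map $\iota$ on $Y'$, with $s$ in place of $n$. The axioms of $T$ provide $x\in M\setminus\iota(Y')$ satisfying $(*)$ over $\iota(Y')$, and we put $\iota(x')=x$. The $n$-diagram is preserved. If $r\leq n$ and $f_{r,i}(x')=x'$, then the first part of $(*)$ gives $f_{r,i}(x)\notin\iota(Y')$, and the second part gives $f_{r,i}(x)=x$.
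\end{proof}

Given finitely many atomic or negated atomic sentences true in $B$, with parameters from $B$, choose $X\cup Y$ containing the values of all their subterms, and choose $n$ bounding the levels of their symbols. The map $\iota$ preserves these sentences. By saturation, $B$ embeds into $M$ over $A$.
\end{proof}

We write $\Tord$ and $\Tcirc$ for the theories obtained from Examples \ref{ex:ord} and \ref{ex:circ}.

\section{Reduction from labels to positions}\label{sec:reduction}

We work in $\M\models T$. Since all functions are unary, any union of substructures is a substructure. Finitely generated substructures are countable.

Let $(A_j)_{j<\omega}$ be an indiscernible sequence of enumerated substructures. Its \emph{root} $R$ is the set of elements occupying a coordinate which is constant along the sequence. Then $A_i\cap A_j=R$ for $i\neq j$. Indeed, an equality $a_0^\alpha=a_1^\beta$ between coordinates gives $a_0^\alpha=a_2^\beta=a_1^\alpha$ by indiscernibility.

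\begin{lem}\label{lem:copy}
Let $(A_j)_{j<\omega}$ be as above, and let $X$ be a small substructure with $X\cap A_0\subseteq R$. Let $S$ be the disjoint union of $A=\bigcup_jA_j$ and $X\setminus R$. Let $\sigma_j:X\cup A_0\to S$ be the identity on $X\setminus R$ and send $A_0$ to $A_j$ coordinatewise. Suppose that $S$ has a position extending that of $A$, such that every $\sigma_j$ preserves positions. Then there is $X'$ in $\M$ with $\tp(X',A_j)=\tp(X,A_0)$ for all $j$.
\end{lem}
\begin{proof}
Transport the structure of $X\cup A_0$ along $\sigma_j$, and call the result $S_j$. It meets $A$ in $A_j$, where the two structures agree by indiscernibility. For $i\neq j$, the structures $S_i$ and $S_j$ meet in the image of $X\cup R$, on which $\sigma_i=\sigma_j$. By Lemma \ref{lem:glue}, $A$ and the $S_j$ are substructures of an admissible structure on $S$. Embed it into $\M$ over $A$, and let $X'$ be the image of $X$. The equality of types follows from quantifier elimination.
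\end{proof}

In $\Tord$, a quantifier-free formula $\chi$ in the language $\{<\}$, evaluated at a tuple $c$ from $\M$, has a probability $\Pr[\chi(c)]$ under the position of $\M$. It depends only on $\tp(c)$.

\begin{prop}\label{prop:ntp2}
$\Tord$ is $\NTP_2$.
\end{prop}
\begin{proof}
Suppose that $(\phi_i(x,a_{i,j}):i<\omega_1,\ j<\omega)$ is an $\inp$-pattern. By Ramsey's theorem and compactness we may take the rows to be mutually indiscernible. Let $b$ realize the column $j=0$, and let $X$ be the substructure generated by $b$. Let $A_{i,j}$ be the substructure generated by $a_{i,j}$, enumerated by terms, and let $R_i$ be the root of the $i$th row.

The sets $A_{i,j}\setminus R_i$ are pairwise disjoint. Within one row this was noted above, and an element common to two rows lies in both roots by mutual indiscernibility. As $X$ is countable, for all but countably many $i$ we have
\begin{equation}\label{eq:root}
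X\cap A_{i,j}\subseteq R_i\quad\text{for all }j.
\end{equation}

The next claim is a case of the preservation of $\NIP$ under randomization \cite{BY09}. We include a proof by the same kind of averaging.

\begin{claim}\label{cla:nip}
For all but countably many $i$, the distribution of the order on the enumerated tuple $(X,A_{i,j})$ does not depend on $j$.
\end{claim}
\begin{proof}
Suppose not. By the pigeonhole principle there are a $p$-tuple $z$ from $X$, a quantifier-free order formula $\chi$ in $p+k$ variables, a number $\gamma>0$, and infinitely many rows, which we number $1,2,\ldots$, such that
\[
\Pr[\chi(z,c_i^{+})]-\Pr[\chi(z,c_i^{-})]\geq\gamma.
\]
Here $c_i^+$ and $c_i^-$ are $k$-tuples occupying the same coordinates in two terms of the $i$th row.

Fix $m$. For $\sigma\in\{\pm1\}^m$, let $o$ be the random order type of $(c_1^{\sigma_1},\ldots,c_m^{\sigma_m})$. By mutual indiscernibility, the distribution of $o$ does not depend on $\sigma$. Let $V_o\subseteq\{0,1\}^m$ consist of all vectors of truth values $(\chi(z',c_i))_{i\leq m}$, where $z',c_1,\ldots,c_m$ lie in a linear order and $(c_1,\ldots,c_m)$ has order type $o$. Inserting the entries of $z'$ one at a time shows that $|V_o|\leq N:=(2mk+2p)^p$. For each $\sigma$ we have
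\[
\sum_{i=1}^m\sigma_i\Pr[\chi(z,c_i^{\sigma_i})]\leq\mathbb{E}_o\max_{v\in V_o}\langle\sigma,v\rangle.
\]
Now average over $\sigma$. The left side becomes at least $m\gamma/2$. On the right, $\mathbb{E}_\sigma e^{t\langle\sigma,v\rangle}\leq e^{mt^2/2}$ for all $t>0$ and $v\in\{0,1\}^m$, so Jensen's inequality gives
\[
\mathbb{E}_\sigma\max_{v\in V_o}\langle\sigma,v\rangle\leq\frac{\log N}{t}+\frac{mt}{2}.
\]
Taking $t=\gamma/2$, we obtain $m\gamma^2/8\leq p\log(2mk+2p)$. This is false for large $m$.
\end{proof}

Choose a row $i$ satisfying both \eqref{eq:root} and Claim \ref{cla:nip}. The position of $X\cup\bigcup_jA_{i,j}$ in $\M$ then satisfies the hypothesis of Lemma \ref{lem:copy}. Hence $\{\phi_i(x,a_{i,j}):j<\omega\}$ is consistent, a contradiction.
\end{proof}

\begin{prop}\label{prop:cycle}
In $\Tord$, every formula $\phi(u,v)$ with parameters which has an infinite chain has a directed cycle.
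\end{prop}
\begin{proof}
Let $e$ be the tuple of parameters, and let $(a_i)_{i<\omega}$ be a chain, which we may take to be indiscernible over $e$. Let $A_i$ be the substructure generated by $a_ie$. The root $R$ of $(A_i)$ contains $e$. Let $\mu$ be the position of $\M$. By Proposition \ref{prop:qe} there is a quantifier-free formula $\psi(u,v)$ over $e$ equivalent to
\[
\exists w\,(\phi(u,w)\land\phi(w,v)).
\]
Let $n\geq1$ bound the levels of its symbols. It is enough to find a cycle for $\psi$.

\smallskip\noindent
\textbf{Step 1}: We satisfy $\psi$ with labels that have room to spare.

Call a finite subset of $A_0\cup A_2$ \emph{mixed} if it lies in neither $A_0$ nor $A_2$. For each mixed $J$ and each $r\geq|J|$, choose $\xi_r(J)\in N_r(J)$ within $\delta_r/2$ of $\mu_J$. A mixed set lies in neither $A_0\cup A_1$ nor $A_1\cup A_2$. So we may glue these two structures along $\mu$ by Lemma \ref{lem:glue}, using the labels $\xi_r(J)$ on mixed sets.

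Embed the result into $\M$ over $R$. By quantifier elimination, the images of $(a_0,a_1)$ and $(a_1,a_2)$ satisfy $\phi$, so the image of $(a_0,a_2)$ satisfies $\psi$. Since $\psi$ is quantifier-free, we conclude:
\begin{itemize}
\item[$(\dagger)$] $\psi(a_0,a_2)$ holds in every structure on $A_0\cup A_2$ which extends $A_0$ and $A_2$ and has $\ell_r(J)=\xi_r(J)$ for all mixed $J$ and $|J|\leq r\leq n$.
\end{itemize}

\smallskip\noindent
\textbf{Step 2}: We close the chain by a random rotation.

Take $m\geq3$ with $1/m\leq\delta_n/2$, and read indices modulo $m$. Let $\tau$ be the permutation of $A_0\cup\ldots\cup A_{m-1}$ which fixes $R$ and sends each $A_i$ to $A_{i+1}$ coordinatewise. Let $\bar\mu$ be the average of the pullbacks of $\mu$ under $\tau^0,\ldots,\tau^{m-1}$. It is a position, and it agrees with $\mu$ on each $A_i$.

Fix $i$, and identify $(A_i,A_{i+1})$ with $(A_0,A_2)$ coordinatewise. All but one of the $m$ rotations take $(A_i,A_{i+1})$ to an increasing pair of the sequence. By indiscernibility, each of the corresponding $m-1$ pullbacks is identified with $\mu$ on $A_0\cup A_2$. So, under this identification, $d(\bar\mu_J,\mu_J)\leq1/m$ for every mixed $J$. For $r\leq n$ the label $\xi_r(J)$ is therefore honest with respect to $\bar\mu$.

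Since $m\geq3$, no set is mixed for two different values of $i$. Glue $A_0,\ldots,A_{m-1}$ along $\bar\mu$, using these labels for $r\leq n$ on each consecutive pair. Embed the result into $\M$ over $R$. By $(\dagger)$, the images of $a_0,\ldots,a_{m-1}$ form a cycle for $\psi$.
\end{proof}

\noindent
\textbf{Proof of Theorem \ref{thm:main}.}
In $\Tord$, write $u\prec v$ if $u\neq v$ and the label $\ell_2(\{u,v\})$ gives the order $u<v$ probability greater than $3/4$. This relation is $\emptyset$-definable. By \eqref{eq:close} and \eqref{eq:const},
\[
\Pr[u<v]=1\quad\Longrightarrow\quad u\prec v\quad\Longrightarrow\quad\Pr[u<v]>2/3.
\]
Give $\mathbb{Q}$ the position concentrated on its usual order, no arrows, and honest labels. This structure is admissible, so we may view it as a substructure of $\M$. Choose non-empty rational intervals $(y_\eta,z_\eta)$, for $\eta\in\omega^{<\omega}$, so that the intervals at the immediate successors of $\eta$ lie inside $(y_\eta,z_\eta)$ and have pairwise disjoint closures.

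Consider the formulas $y_\eta\prec x\land x\prec z_\eta$. Along each branch they are finitely satisfiable in $\mathbb{Q}$. The formulas at two siblings are inconsistent. Indeed, if $z<y$ in $\mathbb{Q}$, then the events $x<z$ and $y<x$ are almost surely disjoint, so they cannot both have probability greater than $2/3$. Thus $y\prec x\land x\prec z$ has the tree property.

The theory of the reduct $(\M,\prec)$ is therefore not simple. The conclusions of Propositions \ref{prop:ntp2} and \ref{prop:cycle} pass to reducts. Finally, a strict partial order has no directed cycle, so this theory does not have the strict order property.\qed

\medskip
We now turn to the circle. In $\Tcirc$, let $\theta:\M\to\mathbb{R}/\mathbb{Z}$ represent the position of $\M$. The difference $\theta(u)-\theta(v)$ depends only on $\tp(u,v)$.

\begin{prop}\label{prop:simple}
$\Tcirc$ is simple.
\end{prop}
\begin{proof}
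We check that dividing has local character. Let $b$ be a finite tuple and $A_0$ a small model. Choose $c\in A_0$, let $X$ be the substructure generated by $bc$, and put $C=X\cap A_0$. This set is countable. Let $(A_j)_{j<\omega}$ be any $C$-indiscernible sequence starting with $A_0$. Its root $R$ contains $C=X\cap A_0$.

As $c\in C$, corresponding elements of the $A_j$ have the same value of $\theta$. Hence the position given by $\theta$ on the disjoint union of $\bigcup_jA_j$ and $X\setminus R$ satisfies the hypothesis of Lemma \ref{lem:copy}. It follows that $\tp(b/A_0)$ does not divide over $C$.
\end{proof}

\noindent
\textbf{Proof of Theorem \ref{thm:lascar}.}
We use the simple theory $\Tcirc$. Let $E(u,v)$ be the equivalence relation $\theta(u)=\theta(v)$. It has at most continuum many classes. It is type-definable over $\emptyset$: for $u\neq v$ it says that $\ell_r(\{u,v\})$ is within $3\delta_r$ of the constant position for all $r\geq2$.

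Let $p(u)$ say that every function fixes $u$. By quantifier elimination, $p$ is a complete type. Any set with a position, no arrows and honest labels is admissible, and so embeds into $p(\M)$. In particular, there are realizations of $p$ which are not $E$-equivalent, and they have different Lascar strong types.

For $r\geq2$, choose $\xi_r\in N_r(\{1,2\})$ within $\delta_r/2$ of the constant position. There is a sequence $(u_i)_{i<\omega}$ of distinct realizations of $p$, with $\theta$ constant on it, such that each pair $(u_i,u_j)$ with $i<j$ has the labels $(\xi_r)_{r\geq2}$. All these pairs have the same complete type $q$.

\begin{claim}\label{cla:connected}
If a $\emptyset$-definable equivalence relation $E'$ holds on the realizations of $q$, then all realizations of $p$ are $E'$-equivalent.
\end{claim}
\begin{proof}
By compactness there is $n\geq2$ such that $E'(u,v)$ holds whenever $u,v$ are distinct realizations of $p$ and $(u,v)$ has the labels $\xi_2,\ldots,\xi_n$. Let $a\neq b$ realize $p$. Extend the position of $\{a,b\}$ to a sequence of distinct points $a=w_0,w_1,\ldots,w_m=b$, with $m\geq2$, in which consecutive points are at most $\delta_n/2$ apart on the circle. The labels $\xi_2,\ldots,\xi_n$ are honest for each pair $(w_i,w_{i+1})$. Use them in gluing the substructure $\{a,b\}$ with the new singletons by Lemma \ref{lem:glue}, and embed the result into $\M$ over $\{a,b\}$. Consecutive points are then $E'$-equivalent, so $E'(a,b)$.
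\end{proof}

A $\emptyset$-definable equivalence relation with finitely many classes holds of some pair $(u_i,u_j)$ with $i<j$, hence holds on $q$. By Claim \ref{cla:connected}, all realizations of $p$ have the same strong type. This proves the first assertion.

A $\emptyset$-definable equivalence relation which contains $E$ on $p(\M)$ also holds on $q$, and so has only one class on $p(\M)$. As $E$ has more than one class there, it is not an intersection of such relations. Thus $\Tcirc$ does not eliminate hyperimaginaries.\qed

\subsection*{Remarks and questions}

There is no uniform bound on the length of the cycles in Proposition \ref{prop:cycle}. The relation ``$\ell_r(\{u,v\})$ gives $u<v$ probability at least $1-\delta_r$'' has an infinite chain. It implies $\Pr[u<v]\geq1-4\delta_r$, so it has no cycle of length less than $1/(4\delta_r)$. Thus $\Tord$ has the property $\mathrm{SOP}_n$ of \cite{Sh96} for every $n\geq3$.

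The theories $\Tord$ and $\Tcirc$ are not strong. Indeed, (A3) holds automatically when all labels are honest, and it follows that the formulas $f_{s,1}(x)=y$, for $s\geq1$, give an $\inp$-pattern of infinite depth. So our results leave open the case of finite burden, to which the ultraproducts of $p$-adic fields belong.

\begin{problem}
Does every $\inp$-minimal theory which is not simple have the strict order property? What about strong theories?
\end{problem}

We also do not know whether the phenomenon of Theorem \ref{thm:main} occurs among fields.

\begin{problem}
Is there a field whose theory in the language of rings is $\NTP_2$ and not simple, and does not have the strict order property?
\end{problem}

\end{document}
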